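\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Exp}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
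\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Sparsifying Directed Graphs in Small Space:\\ A Deterministic Nearly-Logspace Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spectral sparsifiers of Eulerian directed graphs are a main ingredient of fast directed Laplacian solvers. Doron, Murtagh, Vadhan, and Zuckerman~\cite{DMVZ20} asked whether they can be computed in small space. We show that they can, deterministically. For $n$-vertex graphs with polynomially bounded integer weights, we prove the following:
\begin{itemize}
\item For $\eps\ge 1/\polylog n$, an $\eps$-sparsifier with $n\cdot\polylog(n)/\eps^2$ arcs can be computed in space $O(\log n\cdot\log\log n)$. It is a reweighted subgraph and has exactly the same in- and out-degrees as the input.
\item The algorithm applies to every directed graph, Eulerian or not, and meets the stronger requirement of \emph{singular value approximation}.
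\item For arbitrary $\eps$, the same space suffices for $n\cdot\poly(\log n,1/\eps)$ arcs. This version also runs in deterministic $\mathsf{NC}$.
\end{itemize}
Our main tool is a substitute for expander decomposition that covers all edges of a graph without recursion. It groups vertices whose PageRank distributions are close in total variation distance, and needs only one round of Laplacian solves.
\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}\label{sec:intro}

A spectral sparsifier replaces a graph by a sparse one that has almost the same Laplacian. Sparsifiers of undirected graphs~\cite{ST11,SS11,BSS12} led to nearly-linear time Laplacian solvers. Their analogue for \emph{Eulerian} directed graphs~\cite{CKPPRSV17} did the same for directed Laplacian systems, and hence for computing stationary distributions and hitting times of Markov chains.

A related line of work studies these tasks when the scarce resource is memory, with the derandomization of logarithmic space as its long-term goal. Laplacian systems can be solved deterministically in nearly logarithmic space, both for undirected graphs~\cite{MRSV17} and for Eulerian ones~\cite{AKMPSV20}. Much less is known about sparsification. Doron, Murtagh, Vadhan, and Zuckerman~\cite{DMVZ20} obtained mildly sparse approximations of undirected graphs in this model. They left the directed case open~\cite[Section~1.5]{DMVZ20}:
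\begin{center}
\emph{Can Eulerian directed graphs be sparsified in small space?}
\end{center}

We answer this question positively. Our algorithm is deterministic, its output has nearly linear size, and for inverse-polylogarithmic error it uses asymptotically no more space than the undirected solver of~\cite{MRSV17}. We know of no earlier algorithm, even a randomized one, that sparsifies general Eulerian graphs in nearly logarithmic space.

\subsection{Background, Problem Definition, and Related Work}

Let $G$ be an Eulerian graph with directed Laplacian $\vec L$, and let $U=(\vec L+\vec L^\top)/2$. Following Cohen et al.~\cite{CKPPRSV17}, an Eulerian graph with Laplacian $\vec L'$ is an \emph{$\eps$-Eulerian approximation} of $G$ if
\begin{equation}\label{eq:eulerian}
|x^\top(\vec L'-\vec L)y|\le \eps\sqrt{x^\top Ux\cdot y^\top Uy}\qquad\text{for all }x,y .
\end{equation}
Singular value (SV) approximation, due to Ahmadinejad et al.~\cite{APPSV23}, is a stronger notion that makes sense for every directed graph (see Problem~\ref{prob:sv}). Both notions impose exact constraints on the degrees, which independent sampling of arcs violates.

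Known algorithms deal with this by decomposing the graph into expanders~\cite{CKPPRSV17,APPSV23}, short cycles~\cite{CGPSSW18}, or pieces of small resistance diameter~\cite{JSSTZ25,PSZZ26}. Most recently, Peng, Sachdeva, Zhang, and Zhao~\cite{PSZZ26} proved that Eulerian sparsifiers with $O(n/\eps^2)$ arcs exist, and that $O(n\log n/\eps^2)$ arcs can be achieved in nearly linear time. These algorithms remove or settle a fraction of the edges and then recurse, for roughly $\log n$ dependent rounds. Composing the rounds would cost roughly $\log^2 n$ space even if each of them ran in logarithmic space.

In the small-space setting, the derandomized square~\cite{RV05,MRSV17,AKMPSV20} sparsifies the square of a graph, but it does not apply to arbitrary graphs. For undirected graphs, \cite{DMVZ20} obtain $O(n^{1+2/k}\log n/\eps^2)$ edges in space $O(k\log n+\log n\log\log n)$, which is $\Theta(\log^2n)$ space at $k=\log n$. Marcussen, Pyne, and Rubinfeld~\cite{MPR26} obtain undirected sparsifiers of nearly linear size in \emph{catalytic} logspace, where the algorithm may also borrow a full memory of polynomial size.

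\subsection{Our Contributions}

In this subsection, weights are polynomially bounded integers and $\Ot(\cdot)$ hides $\polylog n$ factors. Our first result resolves the question above.

\begin{result}\label{res:main}
For $\eps\ge1/\polylog n$, there is a deterministic $O(\log n\log\log n)$-space algorithm that computes an $\eps$-SV sparsifier with $\Ot(n/\eps^2)$ arcs of any directed graph. In particular, Eulerian sparsifiers of this size can be computed in this space.
\end{result}

The output is a reweighted subgraph with the same degrees as the input. For smaller $\eps$, the space in Result~\ref{res:main} grows by $O(\log n\log(1/\eps))$. We can avoid this term by allowing more arcs.

\begin{result}\label{res:variants}
For every $\eps\in(0,1)$, deterministic space $O(\log n\log\log n)$ suffices for an $\eps$-SV sparsifier with $n\cdot\poly(\log n,1/\eps)$ arcs, or with $\Ot(n^{1+\delta}/\eps^2)$ arcs for any constant $\delta>0$. The former can also be computed in deterministic $\mathsf{NC}$.
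\end{result}

Both results rest on a decomposition of undirected graphs.

\begin{result}\label{res:decomp}
Using one round of Laplacian solves and logarithmic space, the edges of an undirected graph can be partitioned into pieces with two properties. Each vertex meets $\polylog n$ pieces. For every vector $x$, the degree-weighted variances of $x$ on the pieces add up to at most $\polylog(n)\cdot x^\top Lx$.
\end{result}

We have not optimized the polylogarithmic factors, and the one in Result~\ref{res:main} is $\log^{37}n$. We do not obtain linear size, or space exactly $O(\log n)$.

\subsection{Our Techniques}

\paragraph{Decomposition.} Let $p^r_u$ be the distribution of a random walk from $u$ that is stopped at an exponential time with mean $r$. We assign an edge $uv$ to the first dyadic scale $r$ at which $p_u^r$ and $p_v^r$ are close. At that scale we group the vertices into small balls in total variation distance. An edge of scale $r$ was still ``long'' at scale $r/2$, and an entropy argument shows that such edges cannot be concentrated anywhere. This gives the variance bound directly, so no edges are left for a recursive call. Bounding the distance between walks from adjacent vertices by entropy is a known method in probability~\cite{KV83,BDKY15}. Our clustering is a derandomized form of ball carving~\cite{LS93,CKR04}. PageRank has long been used to find sparse cuts one at a time~\cite{ACL06}, including in~\cite{PSZZ26}; we use it instead to define a metric.

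\paragraph{Sampling.} Inside a piece, a small additive error in the normalized adjacency matrix is enough, as in~\cite{ST11,CKPPRSV17}. We achieve it in $O(\log\log n)$ rounds, each of which takes roughly the square root of the maximum degree. This schedule follows the gradually increasing independence of Celis, Reingold, Segev, and Wieder~\cite{CRSW13}. As in~\cite{DMVZ20}, a good seed is recognized from the trace of a matrix power.

\paragraph{Restoring the degrees.} We correct the degrees by a flow on the sampled edges. The works~\cite{JSSTZ25,PSZZ26} use electrical flows for this purpose, after each of many small steps. We have to correct the entire error at once. To do so, we show that the error is a demand graph that is spectrally dominated by the sample, and we route any such demand graph with low congestion by coupling random walks.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} The input has integer weights in $[1,W]$, and $N$ denotes $W$ times its number of vertices. We assume that $N$ exceeds a large constant. A graph is \emph{bounded} if it has $N^{O(1)}$ vertices and positive integer weights of size $N^{O(1)}$. In each statement, $n\ge2$ is the number of vertices of the graph at hand.

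Undirected graphs have no loops, and parallel edges are merged. For an undirected graph $F$ with weights $w$, we write $A_F$ for its adjacency matrix, $d_F$ for its vector of weighted degrees, and $L_F=\diag(d_F)-A_F$. We also define
\[
\En_F(x)=x^\top L_Fx,\qquad \|x\|_{d_F}^2=\sum_u d_F(u)x_u^2,\qquad \Var_F(x)=\min_{c\in\mathbb R}\|x-c\one\|_{d_F}^2 .
\]
The indicator vector of $u$ is $\one_u$. Products and inequalities of vectors are entrywise.

\subsection{Problem Definition}

Let $A$ be the adjacency matrix of a directed graph, and let $D_{\rm out}$ and $D_{\rm in}$ be the diagonal matrices of its row and column sums. Set $S_{\rm out}=D_{\rm out}-AD_{\rm in}^{+}A^\top$ and $S_{\rm in}=D_{\rm in}-A^\top D_{\rm out}^{+}A$, where $+$ denotes the pseudoinverse. Minimizing over one coordinate at a time shows that
\begin{equation}\label{eq:schur}
x^\top S_{\rm out}x=\min_{x'}\sum_{u,v}A_{uv}(x_u-x'_v)^2,\qquad y^\top S_{\rm in}y=\min_{y'}\sum_{u,v}A_{uv}(y'_u-y_v)^2 .
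\end{equation}

\begin{problem}[SV sparsification, cf.~\cite{APPSV23}]\label{prob:sv}
Given $A$ and $\eps\in(0,1)$, find a sparse nonnegative matrix $A'$, supported within the support of $A$ and with the same row and column sums, such that
\[
|x^\top(A'-A)y|\le\eps\sqrt{x^\top S_{\rm out}x\cdot y^\top S_{\rm in}y}\qquad\text{for all }x,y .
\]
We call $A'$ an \emph{$\eps$-SV sparsifier} of $A$.
\end{problem}

This differs from the normalization of~\cite{APPSV23} only by a constant factor in $\eps$.

\begin{observation}\label{obs:eulerian}
An $\eps$-SV sparsifier of an Eulerian graph is a $2\eps$-Eulerian approximation.
\end{observation}
\begin{proof}
The degrees are unchanged, so the sparsifier is Eulerian and $\vec L'-\vec L=(A-A')^\top$, where $\vec L=D_{\rm out}-A^\top$. Taking $x'=x$ and $y'=y$ in~\eqref{eq:schur} gives $S_{\rm out},S_{\rm in}\preceq2U$. Hence~\eqref{eq:eulerian} holds with $2\eps$.
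\end{proof}

\subsection{Standard Results on Small-Space Computation}

Algorithms have a read-only input and a write-only output, and only the work tape is counted.

\begin{fact}[Composition]\label{fact:comp}
Suppose $f_1,\dots,f_t$ are computable in space $S_1,\dots,S_t\ge\log N$, and all intermediate outputs have length $N^{O(1)}$. Then their composition is computable in space $O(S_1+\dots+S_t)$.
\end{fact}

Running a subroutine separately on $N^{O(1)}$ inputs costs the space of one call plus $O(\log N)$. Undirected connectivity is decidable in logarithmic space~\cite{Rei08}. Our only linear-algebraic subroutine is the following.

\begin{proposition}[\cite{MRSV17}]\label{prop:solver}
Given a connected bounded undirected graph with Laplacian $L$ and $\zeta\ge N^{-O(1)}$, one can deterministically compute a symmetric matrix $Y$ with $(1-\zeta)L^+\preceq Y\preceq(1+\zeta)L^+$ in space $O(\log N\log\log N)$.
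\end{proposition}

\subsection{PageRank Distributions}

Let $H=(V,w)$ be an undirected graph with Laplacian $L$. For a \emph{scale} $r>0$, let $Q_r=(I+rL)^{-1}$. This matrix is symmetric and nonnegative, and its rows sum to one. We write $p^r_u$ for its row $u$ and omit $r$ when it is clear. The identity $(I+rL)Q_r=I$ reads
\begin{equation}\label{eq:pr}
(1+r\,d_H(u))\,p_u=\one_u+r\sum_vw_{uv}\,p_v .
\end{equation}
The support of $p_u$ is exactly the connected component of $u$.

\begin{corollary}\label{cor:pr}
If $H$ is bounded and $r\in[N^{-O(1)},N^{O(1)}]$ is a power of two, then the entries of $Q_r$ can be computed to within any $\zeta\ge N^{-O(1)}$ in space $O(\log N\log\log N)$.
\end{corollary}
\begin{proof}
Multiply the weights by $r$ and join a new vertex $o$ to every vertex by an edge of weight one. If $\hat L$ is the new Laplacian, then $Q_r(u,z)=(\one_u-\one_o)^\top\hat L^+(\one_z-\one_o)$. The new graph is connected, it is bounded after scaling, and $\|\hat L^+\|\le N^{O(1)}$ by Fact~\ref{fact:gap}. Now apply Proposition~\ref{prop:solver}.
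\end{proof}

For distributions $p$ and $p'$, let $\TV(p,p')=\frac12\|p-p'\|_1$ and $\Hel^2(p,p')=\|\sqrt p-\sqrt{p'}\|_2^2$. With natural logarithms in the KL-divergence, we have the standard inequalities
\begin{equation}\label{eq:div}
\TV(p,p')^2\le\Hel^2(p,p')\le\KL(p'\,\|\,p).
\end{equation}

\section{A Graph Decomposition Without Recursion}\label{sec:decomp}

This section formalizes Result~\ref{res:decomp}.

\begin{theorem}\label{thm:decomp}
There is a deterministic $O(\log N\log\log N)$-space algorithm that partitions the edges of a bounded undirected graph $H$ into subgraphs $F_1,\dots,F_t$ such that:
\begin{enumerate}
\item every vertex is incident to $O(\log^4N)$ of the subgraphs;
\item for every vector $x$, we have $\sum_i\Var_{F_i}(x)\le K\cdot\En_H(x)$, where $K=O(\log^5N)$.
\end{enumerate}
\end{theorem}

An expander $F$ satisfies $\Var_F(x)=O(\En_F(x))$. Our pieces need not be expanders, but the second item is what one would get by summing these inequalities over an expander decomposition. It is all that we need.

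Throughout the section, $H=(V,w)$ is fixed, $L=L_H$, and $\En=\En_H$.

\subsection{A High-Level Overview of the Proof of Theorem~\ref{thm:decomp}}

The proof is organized around one quantity.

\begin{definition}
The \emph{load} of a nonnegative vector $\nu$ at scale $r$ is $\load_r(\nu)=\max_u\,(rQ_r\nu)(u)$.
\end{definition}

Equivalently, it is the largest expected integral of $\nu$ along a continuous-time walk that runs for an exponential time with mean $r$. Step one shows that walks started from a vector of small load change $x$ only a little. Step two shows that the Hellinger lengths of the edges have small load. Step three assigns each edge a scale so that the degrees at every scale have small load. Step four groups the edges of each scale into small balls.

\subsection{Step One: Vectors of Small Load}

We first show that small load is equivalent to a quadratic inequality, up to a logarithmic factor. The converse direction uses the classical truncation argument of De Giorgi and Stampacchia.

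\begin{lemma}\label{lem:load}
Let $\nu\ge0$ and $\kappa>0$, and consider the inequality
\begin{equation}\label{eq:form}
\ip{\nu}{f^2}\le\kappa\left(\En(f)+\|f\|_2^2/r\right)\qquad\text{for all }f .
\end{equation}
\begin{enumerate}
\item If $\load_r(\nu)\le\kappa$, then~\eqref{eq:form} holds.
\item If~\eqref{eq:form} holds, then $\load_r(\nu)\le\kappa(1+\ln n)$.
\item We always have $\load_{2r}(\nu)\le2\load_r(\nu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, the nonnegative matrix $rQ_r\diag(\nu)$ has row sums at most $\kappa$, so its spectral radius is at most $\kappa$. It is similar to the symmetric matrix $(rQ_r)^{1/2}\diag(\nu)(rQ_r)^{1/2}$. Hence $\diag(\nu)\preceq\kappa(rQ_r)^{-1}=\kappa(L+I/r)$.

For the second item, let $\phi=rQ_r\nu\ge0$, so that $(L+I/r)\phi=\nu$. For $t\ge0$, put $f_t=\max(\phi-t,0)$ and $m(t)=\ip{\nu}{f_t^2}$. Across each edge, $f_t$ changes in the same direction as $\phi$ and by no more. Also $0\le f_t\le\phi$. Therefore
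\begin{equation}\label{eq:trunc}
\En(f_t)+\|f_t\|_2^2/r\le f_t^\top(L+I/r)\phi=\ip{\nu}{f_t}.
\end{equation}
Together with~\eqref{eq:form}, this gives $m(t)\le\kappa\ip{\nu}{f_t}=-\kappa m'(t)/2$, and so $m(t)\le m(0)e^{-2t/\kappa}$. By Cauchy--Schwarz, $\ip{\nu}{f_t}\le\sqrt{\|\nu\|_1m(t)}$, which at $t=0$ yields $m(0)\le\kappa^2\|\nu\|_1$. Taking $f=\one$ in~\eqref{eq:form} yields $\|\nu\|_1\le\kappa n/r$. Substituting these bounds in~\eqref{eq:trunc},
\[
\|f_t\|_2^2\le r\sqrt{\|\nu\|_1m(t)}\le r\kappa\|\nu\|_1e^{-t/\kappa}\le\kappa^2ne^{-t/\kappa}.
\]
At $t=\kappa\ln n$ we get $f_t\le\kappa$, that is, $\phi\le\kappa(1+\ln n)$.

The third item follows from the resolvent identity $2rQ_{2r}=(I+Q_{2r})\cdot rQ_r$, because $Q_{2r}$ is stochastic.
\end{proof}

The next lemma is the source of the variance bound in Theorem~\ref{thm:decomp}.

\begin{lemma}\label{lem:move}
If $\load_r(\nu)\le\kappa$, then for every $x$,
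\[
\sum_u\nu(u)\sum_zp_u(z)(x_u-x_z)^2\le2\kappa\,\En(x).
\]
\end{lemma}
\begin{proof}
Let $y=Q_rx$ and $f=x-y=rLy$. The inner sum equals $f_u^2+s_u$, where $s=Q_r(x^2)-y^2$ is the vector of variances of $x$ under the distributions $p_u$. Let $\Gamma(u)=\sum_vw_{uv}(y_u-y_v)^2$. Then $L(y^2)=2y\cdot Ly-\Gamma$, and so
\[
(I+rL)s=x^2-y^2-2yf+r\Gamma=f^2+r\Gamma .
\]
The right side is nonnegative, and $\sum_u\Gamma(u)=2\En(y)$. Thus
\[
\ip{\nu}{s}=\ip{Q_r\nu}{f^2+r\Gamma}\le\kappa\left(\|f\|_2^2/r+2\En(y)\right).
\]
By Lemma~\ref{lem:load}, we also have $\ip{\nu}{f^2}\le\kappa(\En(f)+\|f\|_2^2/r)$. We add the two bounds and use
\[
\En(x)=\En(y)+\En(f)+2f^\top Ly=\En(y)+\En(f)+2\|f\|_2^2/r. \qedhere
\]
\end{proof}

\subsection{Step Two: An Entropy Bound}

For a graph $P$ on $V$ with weights $c$, define
\[
\nu^r_P(u)=\sum_vc_{uv}\Hel^2(p_u^r,p_v^r),
\]
where the distributions are still those of $H$. Theorem~\ref{thm:decomp} only needs the case $P=H$. The general case is used in Section~\ref{sec:route}.

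\begin{lemma}\label{lem:entropy}
If $L_P\preceq\gamma L$, then $\load_r(\nu_P^r)\le\gamma(2+\ln n)^2$ for every $r>0$.
\end{lemma}
\begin{proof}
We begin with $P=H$. Let $h(u)\in[0,\ln n]$ be the Shannon entropy of $p_u$. Take the inner product of~\eqref{eq:pr} with $-\ln p_u$ over the component of $u$. This gives
\[
(1+r\,d_H(u))\,h(u)=-\ln p_u(u)+r\sum_vw_{uv}\bigl(h(v)+\KL(p_v\,\|\,p_u)\bigr).
\]
By~\eqref{eq:div}, it follows that $(I+rL)h\ge r\nu_H^r$. We multiply by the nonnegative matrix $Q_r$ to get $rQ_r\nu_H^r\le h$. Hence $\load_r(\nu^r_H)\le\ln n$.

For general $P$, we may assume $\gamma=1$ by scaling. Fix a vector $f$ and define $g_z(u)=f(u)\sqrt{p_u(z)}$ for each $z\in V$. Write $\alpha_{uv}=\frac12\Hel^2(p_u,p_v)=1-\ip{\sqrt{p_u}}{\sqrt{p_v}}\in[0,1]$. Expanding the square,
\[
\sum_z(g_z(u)-g_z(v))^2=(1-\alpha_{uv})(f(u)-f(v))^2+\alpha_{uv}\left(f(u)^2+f(v)^2\right).
\]
We sum this identity over the edges of $P$ and over the edges of $H$:
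\[
\tfrac12\ip{\nu^r_P}{f^2}\le\sum_z\En_P(g_z)\le\sum_z\En(g_z)\le\En(f)+\tfrac12\ip{\nu^r_H}{f^2}.
\]
By the first item of Lemma~\ref{lem:load} applied to $\nu_H^r$, the vector $\nu^r_P$ satisfies~\eqref{eq:form} with $\kappa=2+\ln n$. The second item of that lemma completes the proof.
\end{proof}

\subsection{Step Three: Assigning a Scale to Every Edge}

\begin{lemma}\label{lem:scales}
Let $H$ and $P$ be bounded graphs on $V$ with $L_P\preceq\gamma L$, and let $\tau\in[1/N,1/4]$. In space $O(\log N\log\log N)$, one can compute a set of $O(\log N)$ scales, a pseudometric $\rho_r$ on $V$ for each scale $r$, and a partition of the edges of $P$ into graphs $P_r$, such that:
\begin{enumerate}
\item $|\rho_r(u,v)-\TV(p^r_u,p^r_v)|\le\tau/2$ for all $u,v$;
\item $\rho_r(u,v)\le\tau$ for every edge $uv$ of $P_r$;
\item $\load_r(d_{P_r})=O(\gamma\tau^{-2}\log^2N)$.
\end{enumerate}
The scales are powers of two in $[N^{-O(1)},N^{O(1)}]$.
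\end{lemma}
\begin{proof}
Let $r_0$ be the largest power of two with $r_0\max_ud_H(u)\le1/4$, and let $r_1$ be the smallest with $r_1\ge2n^3/\tau$. The scales are the powers of two from $r_0$ to $r_1$. Compute $\tilde p^r_u$ to within $\tau/(2n)$ in each entry by Corollary~\ref{cor:pr}, and set $\rho_r(u,v)=\frac12\|\tilde p^r_u-\tilde p^r_v\|_1$. This gives the first item.

Put an edge $uv$ of $P$ in $P_r$ for the least scale $r$ with $\rho_r(u,v)\le\tau$. We check that this scale exists and exceeds $r_0$. Since $L_P\preceq\gamma L$, the vertices $u$ and $v$ lie in one component of $H$. By Fact~\ref{fact:gap},
\[
\|Q_{r_1}(\one_u-\one_v)\|_1\le\sqrt{2n}\cdot n^2/r_1\le\tau,
\]
so $\rho_{r_1}(u,v)\le\tau$. At scale $r_0$, Equation~\eqref{eq:pr} gives $p_u(u),p_v(v)\ge4/5$. Hence $\rho_{r_0}(u,v)\ge3/5-\tau/2>\tau$.

Every edge $uv$ of $P_r$ therefore has $\rho_{r/2}(u,v)>\tau$. By~\eqref{eq:div}, it has $\Hel^2(p_u^{r/2},p_v^{r/2})\ge\tau^2/4$. It follows that $d_{P_r}\le4\tau^{-2}\nu_P^{r/2}$. Lemma~\ref{lem:entropy} and the third item of Lemma~\ref{lem:load} now bound the load.
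\end{proof}

\subsection{Step Four: Clustering in Logarithmic Space}

\begin{lemma}\label{lem:cluster}
Let $T=\lfloor\log_2n\rfloor+1$. Given a pseudometric $\rho$ on $n$ points and $\tau>0$, with $O(\log N)$-bit values, one can compute in space $O(\log N)$ a list of clusters such that:
\begin{enumerate}
\item each cluster lies within distance $2T\tau$ of some point, called its center;
\item each point is in $O(\log^3n)$ clusters;
\item any two points at distance at most $\tau$ share a cluster.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a pairwise independent family of hash functions from the points to $\{0,1\}^{T+2}$, with seeds of $O(\log n)$ bits. For a seed $s$ and indices $i\in[T+2]$ and $j\in[T]$, call a point a \emph{center} if the first $i$ bits of its hash are zero. The cluster of a center $z$ consists of the points for which $z$ is the only center within distance $2j\tau$. For fixed $(s,i,j)$, these clusters are disjoint and satisfy the first item.

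Fix $u,v$ with $\rho(u,v)\le\tau$. Since $2^T>n$, there is $j\in[T]$ such that the closed balls $B^-$ and $B^+$ around $u$, of radii $(2j-1)\tau$ and $(2j+1)\tau$, satisfy $|B^+|\le2|B^-|$. Choose $i$ with $2^{-i}|B^+|\in(1/4,1/2]$. Consider the event that $B^+$ contains exactly one center and that this center lies in $B^-$. By pairwise independence, its probability over $s$ is at least
\[
2^{-i}|B^-|\cdot\left(1-2^{-i}|B^+|\right)\ge1/16 .
\]
On this event, both $u$ and $v$ are in the cluster of that center.

By Proposition~\ref{prop:hit} and a union bound over the pairs, some string of $O(\log n)$ bits generates a list of $O(\log n)$ seeds that contains a successful seed for every pair. We try all strings and keep the first one for which the third item holds. The output consists of the clusters of all triples $(s,i,j)$ with $s$ in the list.
\end{proof}

\subsection{Putting Everything Together: Proof of Theorem~\ref{thm:decomp}}

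Apply Lemma~\ref{lem:scales} with $P=H$, $\gamma=1$, and $\tau=1/(20T)$, to obtain graphs $H_r$. Apply Lemma~\ref{lem:cluster} to each $\rho_r$, and assign each edge of $H_r$ to the first cluster of scale $r$ that contains both endpoints. The edges assigned to one cluster form a piece. There are $O(\log N)$ scales, so each vertex meets $O(\log^4N)$ pieces. The space bound follows from Fact~\ref{fact:comp}.

Fix $x$ and a piece $F$ of scale $r$ with center $o$. Let $c$ be a median of $x$ under $p_o^r$. Each vertex $u$ of $F$ has $\TV(p_u^r,p_o^r)\le1/10+\tau/2\le1/4$. Hence $p_u^r$ gives mass at least $1/4$ to each of the sets $\{z:x_z\le c\}$ and $\{z:x_z\ge c\}$. On one of these sets we have $|x_u-x_z|\ge|x_u-c|$ throughout. Therefore
\[
(x_u-c)^2\le4\sum_zp^r_u(z)(x_u-x_z)^2 .
\]
The degrees in the pieces of scale $r$ add up to $d_{H_r}$. By Lemmas~\ref{lem:move} and~\ref{lem:scales},
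\[
\sum_{F\text{ of scale }r}\Var_F(x)\le4\sum_ud_{H_r}(u)\sum_zp^r_u(z)(x_u-x_z)^2\le8\load_r(d_{H_r})\,\En(x)=O(\log^4N)\cdot\En(x).
\]
Summing over the scales proves the theorem. \qed

\section{Deterministic Sampling with Additive Error}\label{sec:sample}

We next show how to sparsify a single piece, for now with only approximately correct degrees.

\begin{theorem}\label{thm:sample}
Given a bounded undirected graph $F$ and $\eta\in[N^{-O(1)},1)$, one can deterministically compute a bounded reweighted subgraph $\tilde F$ such that
\begin{equation}\label{eq:additive}
|d_{\tilde F}-d_F|\le\eta\,d_F\qquad\text{and}\qquad|x^\top(A_{\tilde F}-A_F)y|\le\eta\|x\|_{d_F}\|y\|_{d_F}\quad\text{for all }x,y,
\end{equation}
with any one of the following guarantees:
\begin{enumerate}
\item[(a)] $O(n\eta^{-2}\log^3N)$ edges, in space $O(\log N\cdot(\log\log N+\log(1/\eta)))$;
\item[(b)] $n\cdot\poly(\log N,1/\eta)$ edges, by a composition of $O(\log\log N)$ logspace steps;
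\item[(c)] $O(n^{1+\delta}\eta^{-2}\log^3N)$ edges for any constant $\delta>0$, in space $O(\log N)$.
\end{enumerate}
\end{theorem}

For an edge $e=uv$, let $\chi_e=\one_u+\one_v$. For a set $E$ of unweighted edges, let $M(E)=\sum_{e\in E}\chi_e\chi_e^\top$. The diagonal of $M(E)$ holds the degrees, and the rest is the adjacency matrix. Let $\ell=\lceil\log_2N\rceil$. The next lemma analyzes one round of sampling. Its cost per moment is $O(\log D)$ bits, where $D$ is the maximum degree, so higher moments become affordable as the degree falls.

\begin{lemma}\label{lem:round}
Let $E$ be the edge set of a simple graph on $n\le N^{O(1)}$ vertices with maximum degree $D$. Let $q\le1$ be a power of two with $qD\ge\ell$, and let $k=O(\ell)$ be even and positive. In space $O(\log N+k\log D)$, one can find $S\subseteq E$ with
\[
\left\|q^{-1}M(S)-M(E)\right\|\le C\,(2n)^{1/k}\sqrt{\frac{\ell}{qD}}\cdot D,
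\]
where $C\ge1$ is a constant.
\end{lemma}
\begin{proof}
Give each edge $\log_2(1/q)$ bits, and let $\xi_e$ be their AND. Let $S=\{e:\xi_e=1\}$ and
\[
Z=q^{-1}M(S)-M(E)=\sum_e(\xi_e/q-1)\chi_e\chi_e^\top .
\]
Suppose first that the bits are independent and uniform. The summands have mean zero and norm at most $2/q$. Their squares have total expectation at most $(2/q)M(E)\preceq(4D/q)I$. By Proposition~\ref{prop:bern}, for each $s\ge0$, with probability at least $1-e^{-s}$,
\[
\|Z\|\le4\sqrt{D(s+\ln2n)/q}+3(s+\ln2n)/q .
\]
We integrate this bound, using $k,\ln n=O(\ell)$ and $\ell\le qD$. The result is $\Exp\|Z\|^k\le R^k$ for $R=C\sqrt{D\ell/q}\ge1$. Hence $\Exp\tr Z^k\le nR^k$.

Now draw the bits from a $\beta$-biased distribution with $\beta=(2D)^{-2k}$ (Proposition~\ref{prop:bias}). The trace $\tr Z^k$ is a linear combination of products $\prod_{i=1}^k(\xi_{e_i}/q-1)$. The coefficients are nonnegative, and they sum to $\tr M(E)^k\le n(2D)^k$. An AND has Fourier $\ell_1$-norm one, so each product has Fourier $\ell_1$-norm at most $(1/q+1)^k\le(2D)^k$. The expectation of $\tr Z^k$ therefore changes by at most $\beta n(2D)^{2k}=n$. Some seed thus has $\|Z\|^k\le\tr Z^k\le2nR^k$.

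We output the set $S$ of the first seed that minimizes $\tr Z^k$. A seed has $O(\log N+k\log D)$ bits. Each row of $Z$ has at most $D+1$ nonzero entries, and they are integers of absolute value at most $D^2$. We can therefore evaluate the trace exactly by enumerating closed walks, each described by a start vertex and $k$ choices among at most $D+1$ options. This also takes space $O(\log N+k\log D)$.
\end{proof}

\begin{lemma}\label{lem:bounded}
Let $E$ be the edge set of a simple graph on $n\le N^{O(1)}$ vertices with degrees at most $D$, and let $\eta\in[N^{-O(1)},1)$. One can find $S\subseteq E$ and an integer $\omega\le N^{O(1)}$ with $\|\omega M(S)-M(E)\|\le\eta D$. The three resource bounds of Theorem~\ref{thm:sample} suffice for maximum degree $O(\ell/\eta^2)$, $O(\ell^4/\eta^8)$, and $O(n^\delta\ell/\eta^2)$ in $S$, respectively.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:round} repeatedly. Round $i$ starts with an edge set $E_i$ of maximum degree $D_i$ and uses parameters $q_i$ and $k_i$. We write $\eta_iD_i$ for our bound on its error. The diagonal entries show that $D_{i+1}\le q_iD_i(1+\eta_i)$.

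\emph{Phase one.} This phase runs while $D_i\ge D^*=(16C\sqrt\ell/\eta)^8$. Choose $q_i$ with $q_i^2D_i\in[1,4)$, and let $k_i$ be the least even integer with $D_i^{k_i}\ge(2n)^8$. Then $q_iD_i\ge\sqrt{D_i}\ge\ell$, the round uses space $O(\log N)$, and we may take
\[
\eta_i=C\sqrt\ell\,D_i^{-1/8}\le\eta/16 .
\]
Moreover, $D_{i+1}\le4\sqrt{D_i}\le\min(D_i^{2/3},D_i/256)$. So there are $O(\log\log N)$ rounds, and $\eta_i$ at least doubles in each. The $\eta_i$ of this phase thus sum to at most $\eta/8$.

\emph{Phase two.} Given an even $k$, let $\Lambda=\lceil(8C)^2(2n)^{2/k}\ell/\eta^2\rceil$. If the current maximum degree $D_i$ exceeds $\Lambda$, run one round with $q_iD_i\in[\Lambda,2\Lambda)$. It has $\eta_i\le\eta/8$ and leaves maximum degree at most $4\Lambda$.

For (a), run both phases, with $k$ the least even integer such that $2^k\ge2n$. Phase two then uses space $O(\log N\log D^*)$. For (b), run only phase one. For (c), run only phase two, with a constant $k\ge2/\delta$.

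In every case $\sum_i\eta_i\le\eta/4$. With $\omega_i=\prod_{j<i}q_j^{-1}$, we have $\omega_iD_i\le D\prod_j(1+\eta_j)\le2D$. By the triangle inequality, the final error is at most $\sum_i\omega_i\eta_iD_i\le\eta D$. The final weight $\omega$ is at most $\prod_iD_i\le n^3$, where the product is over the rounds performed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Expand the weights in binary, so that $F=\sum_b2^bF^b$ for simple unweighted graphs $F^b$ with degrees $d^b$. Put an edge $uv$ of $F^b$ in bucket $(b,D)$, where $D$ is the power of two with $D/2<\min(d^b(u),d^b(v))\le D$. There are $O(\log^2N)$ buckets. Bucket $(b,D)$ has at most $nD$ edges, since each of them has an endpoint of degree at most $D$.

Within a bucket, split each vertex $u$ of bucket degree $d$ into $c_{b,D}(u)=\lceil d/D\rceil$ copies of degree at most $D$. This creates at most $3n$ copies. A vertex $u$ meets the bucket only if $D<2d^b(u)$, so
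\begin{equation}\label{eq:copies}
\sum_{b,D}2^bD\,c_{b,D}(u)\le\sum_b2^b\left(d^b(u)+4d^b(u)\right)=5d_F(u).
\end{equation}
Apply Lemma~\ref{lem:bounded} with error $\eta/10$ to each split bucket, give the selected edges weight $2^b\omega$, and merge the copies again. Let $\tilde F$ be the sum of the resulting graphs.

In bucket $(b,D)$, the degree of each copy changes by at most $2^bD\eta/10$. The adjacency matrix of the split graph therefore changes by at most $2^bD\eta/5$ in norm. The first bound and~\eqref{eq:copies} give the claim about degrees. By the second bound, the bucket contributes at most
\[
\frac\eta5\Bigl(\sum_u2^bD\,c_{b,D}(u)x_u^2\Bigr)^{1/2}\Bigl(\sum_u2^bD\,c_{b,D}(u)y_u^2\Bigr)^{1/2}
\]
to $|x^\top(A_{\tilde F}-A_F)y|$. Cauchy--Schwarz over the buckets and~\eqref{eq:copies} complete the proof of~\eqref{eq:additive}. The size bounds follow by summing over the buckets.
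\end{proof}

\section{Routing Spectrally Dominated Demands}\label{sec:route}

A \emph{flow} in $H=(V,w)$ is an antisymmetric function $J(a,b)$ supported on the edges of $H$. Its divergence is $\dv J(a)=\sum_bJ(a,b)$. The next theorem is our tool for repairing degrees.

\begin{theorem}\label{thm:route}
Let $H$ and $P$ be bounded undirected graphs on $V$, with weights $w$ and $c$, such that $L_P\preceq\gamma L_H$ for some $\gamma\in[N^{-O(1)},1]$. Fix an orientation of $P$. In deterministic space $O(\log N\log\log N)$, one can compute a flow $J$ in $H$, whose values are $O(\log N)$-bit dyadic rationals, such that
\[
\dv J=\sum_{(u,v)\in P}c_{uv}(\one_u-\one_v)\qquad\text{and}\qquad|J(a,b)|\le O(\gamma\log^3N)\cdot w_{ab}\quad\text{for all }a,b .
\]
\end{theorem}

To route from $u$ to $v$, we send flow from each of them to the common part of $p_u$ and $p_v$. The following lemma gives a flow from $u$ to any prescribed part of $p_u$.

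\begin{lemma}\label{lem:flow}
Fix a scale $r$, a vertex $u$, and $\theta\in[0,1]^V$. Let $\phi=Q_r\theta$ and
\[
J_{u,\theta}(a,b)=r\,w_{ab}\bigl(p_u(a)\phi(b)-p_u(b)\phi(a)\bigr).
\]
Then $\dv J_{u,\theta}=\ip{p_u}{\theta}\one_u-p_u\cdot\theta$ and $|J_{u,\theta}(a,b)|\le r\,w_{ab}(p_u(a)+p_u(b))$.
\end{lemma}
\begin{proof}
The bound holds because $0\le\phi\le1$. Since $rL_Hp_u=\one_u-p_u$ and $rL_H\phi=\theta-\phi$,
\[
\dv J_{u,\theta}=\phi\cdot rL_Hp_u-p_u\cdot rL_H\phi=\phi(u)\one_u-p_u\cdot\theta .
\]
Finally, $\phi(u)=\ip{p_u}{\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:route}]
Apply Lemma~\ref{lem:scales} with $\tau=1/4$. Let $\zeta$ be a sufficiently small inverse polynomial in $N$. At every scale, compute nonnegative vectors $\tilde p_u$ within $\zeta$ of $p_u$ in each entry.

Consider an arc $(u,v)$ of $P_r$, so that $\TV(p_u,p_v)\le3/8$ at scale $r$. Let $\mu=\min(\tilde p_u,\tilde p_v)$. Then $\|\mu\|_1\ge5/8-n\zeta\ge1/2$. Define $\theta=\mu/\tilde p_u$ and $\theta'=\mu/\tilde p_v$, with $0/0=0$, and set
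\[
J^{uv}=\frac{J_{u,\theta}-J_{v,\theta'}}{\|\mu\|_1}.
\]
Both $p_u\cdot\theta$ and $p_v\cdot\theta'$ are within $\zeta$ of $\mu$ in each entry. By Lemma~\ref{lem:flow}, $\dv J^{uv}$ is within $O(n\zeta)$ of $\one_u-\one_v$ in each entry.

Let $J^*=\sum_{(u,v)\in P}c_{uv}J^{uv}$. By Lemma~\ref{lem:flow} and the symmetry of $Q_r$,
\[
|J^*(a,b)|\le2w_{ab}\sum_r\Bigl((rQ_rd_{P_r})(a)+(rQ_rd_{P_r})(b)\Bigr)\le4w_{ab}\sum_r\load_r(d_{P_r})=O(\gamma\log^3N)\cdot w_{ab}.
\]

It remains to compute the flow and make its divergence exact. In the formula for $J^*$, replace each $Q_r$ by its approximation, and round the quotients and the final values to dyadic rationals with error at most $\zeta$. The formula is a sum of $N^{O(1)}$ products, each with $O(1)$ factors of size $N^{O(1)}$. So we obtain, in logarithmic space, a flow $\tilde J$ within $\zeta N^{O(1)}$ of $J^*$ on every edge. The exponent here does not depend on $\zeta$.

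Let $\sigma$ be the required divergence minus $\dv\tilde J$. It has entries of size $\zeta N^{O(1)}$. It sums to zero on each component of $H$, because no edge of $P$ joins two components. We route $\sigma$ along a spanning forest of $H$: each forest edge carries the sum of $\sigma$ over one of its two sides. The forest consists of the edges whose endpoints are not connected by earlier edges, so both the forest and these sums are computable in logarithmic space~\cite{Rei08}. For small enough $\zeta$, the final flow differs from $J^*$ by at most $\gamma\le\gamma w_{ab}$ on each edge.
\end{proof}

\section{A Nearly-Logspace Algorithm for Directed Sparsification}\label{sec:main}

We now prove the main theorem. With Observation~\ref{obs:eulerian}, it gives Results~\ref{res:main} and~\ref{res:variants}.

\begin{theorem}\label{thm:main}
Given a directed graph on $n$ vertices with integer weights in $[1,W]$ and $\eps\in(0,1)$, let $N=nW$. One can deterministically compute an $\eps$-SV sparsifier, with $O(\log N)$-bit weights and any one of the following guarantees:
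\begin{enumerate}
\item[(a)] $O(n\eps^{-2}\log^{37}N)$ arcs, in space $O(\log N\cdot(\log\log N+\log(1/\eps)))$;
\item[(b)] $n\cdot\poly(\log N,1/\eps)$ arcs, in space $O(\log N\log\log N)$, or alternatively in parallel time $\polylog N$ with $N^{O(1)}$ processors;
\item[(c)] $O(n^{1+\delta}\eps^{-2}\log^{37}N)$ arcs for any constant $\delta>0$, in space $O(\log N\log\log N)$.
\end{enumerate}
\end{theorem}

The proof uses Theorem~\ref{thm:decomp} twice. The first use makes the degrees in Theorem~\ref{thm:sample} exact, while keeping its additive guarantee. The second use turns that guarantee into SV approximation.

\subsection{Step One: Additive Sparsification with Exact Degrees}

\begin{lemma}\label{lem:exact}
Given a bounded bipartite graph $F$ and $\eta\in[N^{-O(1)},1)$, one can compute a reweighted subgraph $F'$ with $d_{F'}=d_F$ and
\[
|x^\top(A_{F'}-A_F)y|\le\eta\|x\|_{d_F}\|y\|_{d_F}\qquad\text{for all }x,y .
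\]
The algorithm is a composition of Theorem~\ref{thm:decomp}, Theorem~\ref{thm:sample} on each piece with error $\eta_1=\Theta(\eta/\log^8N)$, Theorem~\ref{thm:route}, and $O(1)$ logspace steps. Every edge of $F'$ is selected by one of the calls to Theorem~\ref{thm:sample}.
\end{lemma}
\begin{proof}
Let $X$ and $Y$ be the two sides of $F$. Decompose $F$ into pieces $F_i$ by Theorem~\ref{thm:decomp}. Let $\tilde F_i$ be the output of Theorem~\ref{thm:sample} on $F_i$ with error $\eta_1$, after isolated vertices are discarded. Let $H=\sum_i\tilde F_i$, with weights $w$.

\emph{The sample is a spectral approximation.} Energies do not change when a constant is subtracted from $x$. Applying both parts of~\eqref{eq:additive} to the best shift of $x$ gives $|\En_{\tilde F_i}(x)-\En_{F_i}(x)|\le2\eta_1\Var_{F_i}(x)$. We sum over $i$. If the constant in $\eta_1$ is small enough, then
\[
L_H\succeq(1-2\eta_1K)L_F\succeq L_F/2 .
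\]

\emph{The degree error is a dominated demand.} Define the integer vector $\sigma_i$ to be $d_{F_i}-d_{\tilde F_i}$ on $X$ and $d_{\tilde F_i}-d_{F_i}$ on $Y$. Its entries sum to zero, because both graphs are bipartite. Lay out the positive entries as consecutive intervals starting at zero, and do the same for the absolute values of the negative entries. Let $P_i$ have an arc from each positive vertex to each negative vertex, weighted by the length of the overlap of their intervals. Then $P_i$ has divergence $\sigma_i$, and $d_{P_i}=|\sigma_i|\le\eta_1d_{F_i}$. For every $c$, we have
\[
\En_{P_i}(x)\le2\sum_ud_{P_i}(u)(x_u-c)^2,\qquad\text{and hence}\qquad\En_{P_i}(x)\le2\eta_1\Var_{F_i}(x).
\]
Let $P=\sum_iP_i$, with opposite arcs cancelled against each other. Cancelling preserves the divergence and can only decrease the Laplacian. So $L_P\preceq2\eta_1KL_F\preceq4\eta_1KL_H$.

\emph{The correction.} Theorem~\ref{thm:route} gives a flow $J$ in $H$ with $\dv J=\sum_i\sigma_i$ and $|J(a,b)|\le\lambda w_{ab}$, where $\lambda=O(\eta_1K\log^3N)$. We choose the constant in $\eta_1$ so that $\eta_1,\lambda\le\eta/3$. Give the edge between $a\in X$ and $b\in Y$ the new weight $w_{ab}+J(a,b)\ge0$, and call the result $F'$. This changes the degree of $a\in X$ by $\dv J(a)$ and the degree of $b\in Y$ by $-\dv J(b)$. Hence $d_{F'}=d_F$.

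Finally, $\sum_id_{F_i}=d_F$, so~\eqref{eq:additive} and Cauchy--Schwarz give $|x^\top(A_H-A_F)y|\le\eta_1\|x\|_{d_F}\|y\|_{d_F}$. Since $d_H\le2d_F$, we also have
\[
|x^\top(A_{F'}-A_H)y|\le\lambda\,|x|^\top A_H|y|\le\lambda\|x\|_{d_H}\|y\|_{d_H}\le2\lambda\|x\|_{d_F}\|y\|_{d_F}.
\]
The lemma follows because $\eta_1+2\lambda\le\eta$.
\end{proof}

\subsection{Step Two: Proof of Theorem~\ref{thm:main}}

If $\eps<1/n$, we output the input, so assume $\eps\ge1/n$. As in~\cite{APPSV23}, we pass to the bipartite lift $B$. It has two copies $X$ and $Y$ of the vertex set, and an edge of weight $A_{uv}$ between $u\in X$ and $v\in Y$.

\begin{center}
\fbox{\parbox{0.92\textwidth}{
\textbf{The sparsification algorithm.}
\begin{enumerate}
\item Decompose $B$ into pieces $F_1,\dots,F_t$ by Theorem~\ref{thm:decomp}.
\item Apply Lemma~\ref{lem:exact} to each $F_i$ with $\eta=\eps/K$, to obtain $F_i'$.
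\item Output the $X\times Y$ block $A'$ of $\sum_iA_{F'_i}$.
\end{enumerate}}}
\end{center}

\paragraph{Correctness.} The matrix $A'$ is nonnegative, is supported within $A$, and has the same row and column sums. Let $\Delta_i$ be the $X\times Y$ block of $A_{F'_i}-A_{F_i}$. All its row and column sums are zero. Thus, for vectors $f,g$ on $X\cup Y$ and any constants $c,c'$,
\[
|f_X^\top\Delta_ig_Y|=|(f-c\one)_X^\top\Delta_i(g-c'\one)_Y|\le\eta\,\|f-c\one\|_{d_{F_i}}\|g-c'\one\|_{d_{F_i}} .
\]
Here we applied Lemma~\ref{lem:exact} to the two restrictions, extended by zero. We choose $c$ and $c'$ optimally for each piece and sum. By Cauchy--Schwarz and Theorem~\ref{thm:decomp},
\[
|f_X^\top(A'-A)g_Y|\le\eta\sum_i\sqrt{\Var_{F_i}(f)\Var_{F_i}(g)}\le\eps\sqrt{\En_B(f)\,\En_B(g)} .
\]
Fix $f_X=x$ and $g_Y=y$, and minimize the right side over $f_Y$ and $g_X$. By~\eqref{eq:schur}, the result is the inequality of Problem~\ref{prob:sv}.

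\paragraph{Size.} There are two nested decompositions. The graphs passed to Theorem~\ref{thm:sample} therefore have $O(n\log^8N)$ vertices in total, and at most $2n$ each. Their error parameter is $\eta_1=\Theta(\eps/\log^{13}N)$. In case (a), the number of arcs is
\[
O(n\log^8N)\cdot O(\eta_1^{-2}\log^3N)=O(n\eps^{-2}\log^{37}N).
\]
Cases (b) and (c) follow in the same way.

\paragraph{Space and parallel time.} The algorithm composes $O(1)$ rounds of calls to Corollary~\ref{cor:pr}, one round of calls to Theorem~\ref{thm:sample}, and $O(1)$ logspace steps. Fact~\ref{fact:comp} gives the three space bounds. In case (b), the whole algorithm consists of $O(1)$ rounds of matrix inversions and $O(\log\log N)$ logspace steps. Both kinds of step are in $\mathsf{NC}^2$ (for inversion, see~\cite{Csa76}), which gives the parallel bound. \qed

\appendix
\section{Standard Technical Tools}

\begin{proposition}[Matrix Bernstein~\cite{Tro12}]\label{prop:bern}
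Let $X_1,X_2,\dots$ be finitely many independent symmetric $n\times n$ matrices with $\Exp X_i=0$, $\|X_i\|\le R$, and $\|\sum_i\Exp X_i^2\|\le v$. Then for all $t\ge0$,
\[
\Pr\Bigl[\,\bigl\|\textstyle\sum_iX_i\bigr\|\ge t\Bigr]\le2n\exp\left(-\frac{t^2/2}{v+Rt/3}\right).
\]
\end{proposition}

\begin{proposition}[Small-bias generators~\cite{NN93,AGHP92}]\label{prop:bias}
For every $m$ and $\beta\in(0,1/2)$, there is a generator of $m$ bits, with seed length and space $O(\log(m/\beta))$, under which every nonconstant Fourier character has expectation in $[-\beta,\beta]$. Consequently, the expectation of any function differs from its expectation under uniform bits by at most $\beta$ times its Fourier $\ell_1$-norm.
\end{proposition}

\begin{proposition}[Expander walks~\cite{AKS87}]\label{prop:hit}
For every $m$ and $t$, there is a map from strings of $O(m+t)$ bits to lists of $t$ strings in $\{0,1\}^m$, computable in space $O(m+t)$, with the following property. For every subset of $\{0,1\}^m$ of density at least $1/16$, the list of a uniformly random string misses the subset with probability $2^{-\Omega(t)}$.
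\end{proposition}

\begin{fact}\label{fact:gap}
If an $n$-vertex undirected graph has all weights at least one, then every nonzero eigenvalue of its Laplacian is at least $1/n^2$.
\end{fact}
\begin{proof}
A unit vector orthogonal to the kernel has a coordinate of absolute value at least $n^{-1/2}$, and a coordinate of the opposite sign in the same component. By Cauchy--Schwarz, its energy on a path between these two vertices is at least $1/n^2$.
\end{proof}

\end{document}
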